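\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,mathtools,mathrsfs,enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\m}{\mathfrak m}
\newcommand{\sd}{\mathsf d}
\newcommand{\dd}{\mathrm d}
\newcommand{\sP}{\mathsf P}
\newcommand{\sH}{\mathsf H}
\newcommand{\sN}{\mathsf N}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sfc}{\mathsf c}
\newcommand{\K}{\mathscr K}
\newcommand{\D}{\mathrm D}
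\newcommand{\Leb}{\mathrm L}
\newcommand{\Ch}{\mathsf{Ch}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\BE}{\mathsf{BE}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\theta}{\vartheta}
\DeclareMathOperator{\Lip}{Lip}
\DeclarePairedDelimiter{\pair}{\langle}{\rangle}
\allowdisplaybreaks

\begin{document}

\title[Wasserstein contraction and linearity of the heat flow]{Wasserstein contraction up to a constant and linearity of the heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Heat flow, Wasserstein contraction, Cheeger energy, infinitesimal Hilbertianity, Finsler manifold, weak Bakry--\'Emery condition}

\subjclass[2020]{Primary 53C23, 47H20. Secondary 49Q22, 53C60}

\begin{abstract}
We prove that the heat flow of a metric-measure space with at most Gaussian volume growth is linear as soon as, at each small positive time, it is Lipschitz for the $2$-Wasserstein distance. The Lipschitz constants are arbitrary, and no curvature or dimension bound is assumed. Hence linearity can be dropped from the characterization of $\RCD(K,\infty)$ spaces by contraction. On a non-Euclidean finite-dimensional normed space, where Ohta and Sturm showed that the Lipschitz constant of the heat flow exceeds~$1$, this constant is in fact infinite.
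\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Riemannian framework}

Consider a complete and connected Riemannian manifold, with heat semigroup $(\sP_t)_{t\ge0}$, and let $(\sH_t)_{t\ge0}$ be the induced flow of probability measures. By a theorem of von Renesse--Sturm~\cite{vRS05}, the bound $\mathrm{Ric}\ge K$ holds if and only if
\begin{equation}\label{eq:sharp}
W_2(\sH_t\mu,\sH_t\nu)\le e^{-Kt}\,W_2(\mu,\nu)
\end{equation}
for all $t>0$ and all $\mu,\nu$, where $W_2$ is the $2$-Wasserstein distance. Kuwada~\cite{K10} showed that \eqref{eq:sharp} is dual to the Bakry--\'Emery gradient estimate. Since \eqref{eq:sharp} involves only the distance and the heat flow, it is a natural candidate for a curvature bound in non-smooth spaces.

\subsection{The non-smooth framework: \texorpdfstring{$\RCD(K,\infty)$}{RCD} spaces}

On a metric-measure space $(X,\sd,\m)$, the heat flow is the $\Leb^2$-gradient flow of the Cheeger energy~$\Ch$, see~\cite{C99,AGS14}. It is linear exactly when $\Ch$ is a quadratic form, and the space is then called \emph{infinitesimally Hilbertian}. Adding this requirement to the $\CD(K,\infty)$ condition of Lott--Villani and Sturm~\cite{LV09,S06}, one gets the $\RCD(K,\infty)$ spaces of~\cite{AGS14b,AGMR15}.

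Inequality~\eqref{eq:sharp} holds in every $\RCD(K,\infty)$ space. Conversely, Ambrosio--Gigli--Savar\'e~\cite{AGS15} recovered the $\RCD(K,\infty)$ condition from~\eqref{eq:sharp}, under a mild compatibility condition between distance and energy. Their argument \emph{assumes} that the heat flow is linear, as does Kuwada's duality. Linearity is known to follow from the Evolution Variational Inequality~\cite{AGS14b}, which is a stronger property than~\eqref{eq:sharp}. This leaves the following question.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} Does~\eqref{eq:sharp} by itself imply that the heat flow is linear?
\end{enumerate}

\subsection{The Finsler and sub-Riemannian frameworks}

The closest earlier result is due to Ohta--Sturm~\cite{OS12}. They proved that \eqref{eq:sharp} fails, for every~$K$, on $\R^n$ with a smooth and strongly convex norm which is not Euclidean. These spaces satisfy $\CD(0,n)$. We refer to~\cite{OS09,O21} for the heat flow in Finsler geometry and for the role of contraction in that theory.

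Inequality~\eqref{eq:sharp} fails in the Heisenberg group as well. There, however, a multiplicative constant restores it. By the gradient bounds of Driver--Melcher and Melcher~\cite{DM05,M08}, together with~\cite{K10}, every sub-Riemannian Carnot group satisfies
\begin{equation}\label{eq:weak}
W_2(\sH_t\mu,\sH_t\nu)\le\sfc(t)\,W_2(\mu,\nu)
\end{equation}
with a constant function~$\sfc$. See~\cite{LY26} for recent progress on gradient bounds of this type. Stefani~\cite{St22} took~\eqref{eq:weak}, and the dual \emph{weak Bakry--\'Emery condition} $\BE_w(\sfc,\infty)$, as a curvature condition in its own right. He showed that much of the $\RCD$ theory tolerates the constant, again assuming that the flow is linear.

The theorem of Ohta--Sturm does not exclude that the same remedy works in Finsler geometry. Indeed, on a normed space the best constant in~\eqref{eq:weak} is independent of~$t$ by scaling, and their result says that it is larger than~$1$.
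\begin{enumerate}[label=(Q\arabic*),start=2]
\item\label{Q2} Can a non-linear heat flow satisfy~\eqref{eq:weak} for some finite function~$\sfc$?
\end{enumerate}
To the best of our knowledge, \ref{Q1} has remained open for general metric-measure spaces, and \ref{Q2} even for normed planes.

\subsection{Weak contraction forces linearity}

We answer both questions. Let $(X,\sd)$ be complete and separable, and assume that the measure of concentric balls grows at most like $e^{\beta r^2}$. Our main result, Theorem~\ref{thm:main}, is the implication
\begin{equation*}
\text{\eqref{eq:weak} holds with $\sfc(t)<+\infty$ for all small $t>0$}
\quad\Longrightarrow\quad
\text{$\Ch$ is quadratic.}
\end{equation*}
The function $\sfc$ may blow up as $t\to0^+$. We assume no curvature bound, no doubling or Poincar\'e condition, and no smoothness or reflexivity of the Sobolev space.

Thus the answer to \ref{Q1} is positive and the answer to \ref{Q2} is negative. In particular, on a $\CD(K,\infty)$ space any estimate of the form~\eqref{eq:weak} improves itself to~\eqref{eq:sharp}. On a non-Euclidean finite-dimensional normed space, $\sH_t$ is not $W_2$-Lipschitz for any $t>0$. Our distances are symmetric, so the non-reversible norms allowed in~\cite{OS12} are not covered.

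Our argument resembles a device of~\cite{St22}. One runs the heat flow \emph{while} moving along a curve, and estimates the resulting action in a way that tolerates the constant~$\sfc$. (For the sharp constant, such variations go back to~\cite{OW05,DS08,AGS15}.) In~\cite{St22} the curve is first made regular by averaging over group translations. We instead make it oscillate, and average over the translations of the oscillation.

Here is the formal argument. Fix a test function $\phi$ and let $\Phi_t(u)=\int_X\phi\,\sP_tu\,\dd\m$. Linearizing~\eqref{eq:weak} near a constant density, we find that $\Phi_t$ is Lipschitz for the negative Sobolev norm $\|\cdot\|_{-1}$. Let $\sN(h)$ be the supremum of $\Phi_t(u+h)-\Phi_t(u)$ over all~$u$ and all $t$ in a suitable interval. Then $\sN$ is sublinear and $\sN\le\Lambda\|\cdot\|_{-1}$ for some constant~$\Lambda$. Along the segment $v_\tau=v+\tau h$ we have
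\begin{equation}\label{eq:formal}
\frac{\dd}{\dd\tau}\,\Phi_{t+(1-\tau)\lambda}(v_\tau)
=\Phi'_{t+(1-\tau)\lambda}(v_\tau)\big[h-\lambda\Delta v_\tau\big]
\le\sN(h-\lambda\Delta v_\tau).
\end{equation}
Now suppose that $f_1+f_2+f_3=0$, and let $g$ be a very small function whose differential oscillates among $\dd f_1$, $\dd f_2$ and $\dd f_3$. If we add $g/\lambda$ to~$v$, the endpoints of the segment hardly move, while $\lambda\Delta v_\tau$ becomes close to $\Delta g$. Up to small errors, \eqref{eq:formal} then gives
\begin{equation*}
\sN(h)\le\sN(h-\Delta g).
\end{equation*}
No constant is lost here, so we can iterate $k$ times with independently translated oscillations. The mean of each flux $\nabla g$ is $\frac13(\nabla f_1+\nabla f_2+\nabla f_3)$. The means add up like~$k$, the fluctuations add up like~$\sqrt k$, and the constant $\Lambda$ is paid only once. Hence $\sN$ vanishes on $\Delta f_1+\Delta f_2+\Delta f_3$, and linearity follows.

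Several ingredients are classical. For the linearization of $W_2$, see~\cite{OV00,P18}. Our use of the Hopf--Lax semigroup follows~\cite{K10,GKO13}. The telescoping argument behind~\eqref{eq:formal} is that of the error formula for Lipschitz semigroups in~\cite{B00}, and piecewise affine oscillations have been used as test functions since Morrey~\cite{M52}.

\subsection{Organization of the paper}

Section~\ref{sec:prel} collects the tools of non-smooth calculus that we need. In Section~\ref{sec:lin} we pass from~\eqref{eq:weak} to a Lipschitz bound in the negative Sobolev norm. Section~\ref{sec:action} contains the action estimate and the oscillation argument. In Section~\ref{sec:main} we prove the main theorem and apply it to $\RCD$ spaces, Finsler manifolds and Carnot groups.

\section{Preliminaries}\label{sec:prel}

\subsection{Main assumptions}

Throughout the paper:
\begin{enumerate}[label=(A.\arabic*)]
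\item\label{A1} $(X,\sd)$ is a complete and separable metric space;
\item\label{A2} $\m$ is a non-negative Borel measure with full support, finite on bounded sets;
\item\label{A3} there are $x_0\in X$ and $\alpha,\beta>0$ such that $\m(B_r)\le\alpha e^{\beta r^2}$ for all $r>0$.
\end{enumerate}
Here $B_r$ is the open ball with center $x_0$ and radius~$r$. We write $\Leb^p=\Leb^p(X,\m)$, and $\pair{\cdot,\cdot}$ stands for the scalar product of $\Leb^2$ and for duality pairings. The spaces of bounded and of boundedly supported Lipschitz functions are $\Lip_b(X)$ and $\Lip_{bs}(X)$. The cut-off function
\[
\chi_r=\min\big\{1,\big(2-2\,\sd(\cdot,x_0)/r\big)^+\big\}
\]
is $\frac2r$-Lipschitz, equals $1$ on $B_{r/2}$ and vanishes outside $B_r$.

\subsection{Cheeger energy}

Let $|\D f|(x)=\limsup_{y\to x}|f(y)-f(x)|/\sd(x,y)$ be the slope of~$f$, set to $0$ at isolated points. The Cheeger energy is
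\begin{equation}\label{eq:Ch}
\Ch(f)=\inf\Big\{\liminf_{k\to\infty}\frac12\int_X|\D f_k|^2\,\dd\m: f_k\in\Lip_{bs}(X),\ f_k\to f\text{ in }\Leb^2\Big\}.
\end{equation}
We set $[f]=\sqrt{2\Ch(f)}$. This is a lower semicontinuous seminorm on $\Leb^2$ with values in $[0,+\infty]$. The Sobolev space $\V=\{f\in\Leb^2:[f]<+\infty\}$ is dense in $\Leb^2$, and it is a Banach space for the norm $\|f\|_\V^2=\|f\|_2^2+[f]^2$. For $h\in\Leb^2$ we let
\[
\|h\|_{-1}=\sup\{\pair{h,\psi}:[\psi]\le1\}\in[0,+\infty].
\]
By the Bipolar Theorem, every $\psi\in\Leb^2$ satisfies
\begin{equation}\label{eq:bipolar}
[\psi]=\sup\{\pair{h,\psi}:h\in\Leb^2,\ \|h\|_{-1}\le1\}.
\end{equation}
We regard $\Leb^2$ as a subspace of the dual space $\V'$, and denote its closure there by $\V_0'$.

\subsection{Differentials and vector fields}

We recall the following facts from~\cite[Chapters~1 and~2]{G18}. See~\cite{AGS13} for the equivalence of the definitions of~$\V$.

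There is a linear differential $\dd\colon\V\to\Leb^2(T^*X)$, with values in the cotangent module, such that $\|\,|\dd f|\,\|_2=[f]$. If $f\in\V$ is Lipschitz, then $|\dd f|\le|\D f|$. The differential is \emph{local}: for every $c\in\R$, we have $\dd f=\dd g$ $\m$-a.e.\ on $\{f-g=c\}$. The Leibniz rule $\dd(\zeta f)=\zeta\,\dd f+f\,\dd\zeta$ holds for $f\in\V$ and $\zeta\in\V\cap\Lip_b(X)$.

A \emph{vector field} is an element $b$ of the dual module $\Leb^2(TX)$. Through the pairing $\int_X\omega(b)\,\dd\m$, this module is also the Banach dual of $\Leb^2(T^*X)$. Forms and vector fields can be multiplied by functions in $\Leb^\infty$, and $|\omega(b)|\le|\omega|\,|b|$. By the Hahn--Banach Theorem, the set
\[
\sJ(\omega)=\big\{b\in\Leb^2(TX):\omega(b)=|\omega|^2=|b|^2\ \ \m\text{-a.e.}\big\}
\]
is non-empty for every form $\omega$. We have $\sJ(s\omega)=s\sJ(\omega)$ for $s\in\R$, and
\begin{equation}\label{eq:monotone}
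(\omega-\omega')(b-b')\ge0\quad\m\text{-a.e., whenever }b\in\sJ(\omega),\ b'\in\sJ(\omega').
\end{equation}
Each vector field defines $\dd^*b\in\V'$ by $\pair{\dd^*b,\psi}=\int_X\dd\psi(b)\,\dd\m$.

\begin{lemma}[Subgradients of $\Ch$]\label{lem:subgrad}
Let $f\in\V$ and $j\in\V'$. Then
\begin{equation}\label{eq:subgrad}
\Ch(f+\psi)\ge\Ch(f)+\pair{j,\psi}\quad\text{for all }\psi\in\V
\end{equation}
if and only if $j=\dd^*b$ for some $b\in\sJ(\dd f)$.
\end{lemma}

\begin{proof}
If $b\in\sJ(\dd f)$, then $\frac12|\dd f+\dd\psi|^2\ge(\dd f+\dd\psi)(b)-\frac12|b|^2=\frac12|\dd f|^2+\dd\psi(b)$, which gives~\eqref{eq:subgrad}. Conversely, \eqref{eq:subgrad} implies $|\pair{j,\psi}|\le[f][\psi]$ and $\pair{j,f}=[f]^2$. By the Hahn--Banach Theorem, $j=\dd^*b$ with $\|b\|_2\le[f]$. Since $\int_X\dd f(b)\,\dd\m=[f]^2$, we must have $b\in\sJ(\dd f)$.
\end{proof}

We call a vector field $b$ \emph{regular} if $\dd^*b\in\V_0'$. If $\V$ is reflexive, then every vector field is regular. The next lemma allows us to treat the general case.

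\begin{lemma}[Regular vector fields]\label{lem:regular}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item\label{it:module} If $b$ is regular and $\zeta\in\Leb^\infty$, then $\zeta b$ is regular.
\item\label{it:dense} The functions $f$ such that $\sJ(\dd f)$ contains a regular field are dense in $\V$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Proof of~\ref{it:module}}. Assume first that $\zeta\in\Lip_{bs}(X)$. Multiplication by $\zeta$ is bounded on~$\V$. Its adjoint preserves $\Leb^2$, and hence $\V_0'$. By the Leibniz rule,
\[
\pair{\dd^*(\zeta b),\psi}=\pair{\dd^*b,\zeta\psi}-\pair{\dd\zeta(b),\psi}.
\]
Since $\dd\zeta(b)\in\Leb^2$, the field $\zeta b$ is regular. A general $\zeta\in\Leb^\infty$ is the $\m$-a.e.\ limit of a uniformly bounded sequence $\zeta_k\in\Lip_{bs}(X)$, and then $\zeta_kb\to\zeta b$ in $\Leb^2(TX)$.

\smallskip
\textit{Proof of~\ref{it:dense}}. The unit ball of $\V$ is convex and closed in $\Leb^2$. Hence, by the Bipolar Theorem, $\|\psi\|_\V=\sup\{\pair{h,\psi}:h\in\Leb^2,\ \|h\|_{\V'}\le1\}$ for all $\psi\in\Leb^2$. A bounded functional on $\V_0'$ is represented on $\Leb^2$ by some $\psi\in\Leb^2$. The formula thus yields the known fact that $\V$ is the dual of~$\V_0'$.

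By the Bishop--Phelps Theorem~\cite{BP61}, norm-attaining functionals are dense in the dual of a real Banach space. So, for a dense set of $f\in\V$, there is $j\in\V_0'$ with $\|j\|_{\V'}=\|f\|_\V$ and $\pair{j,f}=\|f\|_\V^2$. This says that $j$ is a subgradient of $\frac12\|\cdot\|_2^2+\Ch$ at~$f$. As the first term is differentiable, $j-f\in\V_0'$ is a subgradient of $\Ch$ at~$f$. We conclude by Lemma~\ref{lem:subgrad}.
\end{proof}

\subsection{Heat semigroup}

The heat flow $(\sP_t)_{t\ge0}$ is the gradient flow of $\Ch$ in $\Leb^2$. By~\cite{B73}, it is a strongly continuous semigroup of $1$-Lipschitz maps. The curve $t\mapsto\sP_tf$ is locally Lipschitz on $(0,+\infty)$, with $\|\partial_t\sP_tf\|_2\le\|f\|_2/t$. In view of Lemma~\ref{lem:subgrad}, for a.e.\ $t>0$ we have
\begin{equation}\label{eq:heat}
\partial_t\sP_tf=-\dd^*b\quad\text{for some }b\in\sJ(\dd\sP_tf).
\end{equation}
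Moreover, $[\sP_tf]\uparrow[f]$ as $t\downarrow0$, and for all $v\in\V$ we have
\begin{gather}
\|\sP_tf\|_2^2+2\int_0^t[\sP_sf]^2\,\dd s=\|f\|_2^2,\label{eq:energy}\\
\|\sP_tf-v\|_2^2\le\|f-v\|_2^2+2t\big(\Ch(v)-\Ch(\sP_tf)\big).\label{eq:EVI}
\end{gather}
By~\cite[Section~4]{AGS14}, $\sP_t$ is $1$-homogeneous and $1$-Lipschitz for the $\Leb^1$-norm. It preserves one-sided bounds by constants and, under~\ref{A3}, the integral of non-negative functions. The map $t\mapsto|\dd\sP_tf|$ is continuous from $(0,+\infty)$ to $\Leb^2$, see~\cite[Lemma~2.1]{St22}.

\subsection{Wasserstein distance and Hopf--Lax semigroup}

For finite measures $\mu,\nu$ with the same mass, $W_2^2(\mu,\nu)$ is the infimum of $\int\sd^2\,\dd\pi$ over their couplings~$\pi$. Let $Q_s\zeta(x)=\inf_y\{\zeta(y)+\sd^2(x,y)/2s\}$ and $Q_0\zeta=\zeta$. Kantorovich duality~\cite[Theorem~5.10]{V09} reads
\begin{equation}\label{eq:kant}
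\frac12W_2^2(\mu,\nu)=\sup\Big\{\int_XQ_1\zeta\,\dd\nu-\int_X\zeta\,\dd\mu:\zeta\in\Lip_b(X)\Big\}.
\end{equation}
For $\zeta\in\Lip_b(X)$, the function $(s,x)\mapsto Q_s\zeta(x)$ is bounded and Lipschitz on $[0,1]\times X$. By~\cite[Section~3]{AGS14},
\begin{equation}\label{eq:HJ}
\frac{\dd^+}{\dd s}Q_s\zeta+\frac12|\D Q_s\zeta|^2\le0\quad\text{on }X,\text{ for all }s>0.
\end{equation}

We denote by $\mathscr D$ the set of probability measures $f\m$ such that $f$ is bounded and has bounded support, and we let $\sH_t(f\m)=(\sP_tf)\m$.

\begin{definition}[$W_2$-Lipschitz heat flow]
We say that $\sH_t$ is \emph{$W_2$-Lipschitz}, with constant $L<+\infty$, if $W_2(\sH_t\mu,\sH_t\nu)\le L\,W_2(\mu,\nu)$ for all $\mu,\nu\in\mathscr D$.
\end{definition}

By homogeneity, this inequality extends to $s\mu$ and $s\nu$ for all $s>0$.

\section{Weak contraction and the negative Sobolev norm}\label{sec:lin}

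\subsection{The increment functional}

Given $\phi\in\Lip_{bs}(X)$, we write $\Phi_t(u)=\pair{\sP_tu,\phi}$. This function is $\|\phi\|_2$-Lipschitz on $\Leb^2$ and satisfies $\Phi_{t+s}=\Phi_t\circ\sP_s$.

\begin{definition}[Increment functional]
For a non-empty set $I\subset(0,+\infty)$, we let
\begin{align*}
\sN_{I,\phi}(h)&=\sup\{\Phi_t(u+h)-\Phi_t(u):u\in\Leb^2,\ t\in I\},\qquad h\in\Leb^2,\\
\K_{I,\phi}&=\{\psi\in\Leb^2:\pair{h,\psi}\le\sN_{I,\phi}(h)\text{ for all }h\in\Leb^2\}.
\end{align*}
We drop the subscripts when they are clear from the context.
\end{definition}

\begin{lemma}[Properties of $\sN$]\label{lem:N}
The set $\K$ is non-empty, convex and weakly compact in $\Leb^2$, and $\sN(h)=\max_{\psi\in\K}\pair{h,\psi}$. Every $\psi\in\K$ satisfies $\|\psi\|_2\le\|\phi\|_2$ and $\|\psi\|_\infty\le\|\phi\|_\infty$.
\end{lemma}

\begin{proof}
The functional $\sN$ is subadditive because the supremum runs over all~$u$. It is positively homogeneous because $\sP_t$ is, and $|\sN(h)|\le\|\phi\|_2\|h\|_2$. Hence it is the support function of~$\K$, which is closed, convex and bounded by $\|\phi\|_2$. In the supremum we may restrict to $u\in\Leb^1\cap\Leb^2$. The $\Leb^1$-contraction property then gives $\sN(h)\le\|\phi\|_\infty\|h\|_1$, and the last bound follows.
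\end{proof}

\subsection{The heat flow near a constant}

If $\m(X)=+\infty$, constants are not admissible densities. The following lemma lets us replace them with characteristic functions of large balls. We set $T_0=1/(16\beta)$.

\begin{lemma}[Approximation of constants]\label{lem:constant}
Let $f\in\Leb^\infty$ have bounded support and let $t\in(0,T_0]$. Then $\sP_t(\one_{B_R}+f)\to1+\sP_tf$ in $\Leb^2$ on every ball as $R\to+\infty$.
\end{lemma}

\begin{proof}
Fix $r>0$, and let $R>r$ be so large that $f=0$ outside $B_R$. For $s\in[0,T_0]$, set $w_s=\sP_s(\one_{B_R}+f)$ and
\[
\xi_s=\exp\Big(-\frac{\big((\sd(\cdot,x_0)-r)^+\big)^2}{8(2T_0-s)}\Big).
\]
By~\ref{A3}, we have $\xi_s\in\V\cap\Lip_b(X)$, and $s\mapsto\xi_s$ is of class $C^1$ in $\Leb^2\cap\Leb^\infty$. Also, $2|\dd\xi_s|^2+\xi_s\partial_s\xi_s\le0$. Testing~\eqref{eq:heat} with $(w_s-1)\xi_s^2$ and using Young's inequality, for a.e.\ $s$ we get
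\begin{align*}
\frac{\dd}{\dd s}\int_X(w_s-1)^2\xi_s^2\,\dd\m
&\le-\int_X\xi_s^2|\dd w_s|^2\,\dd\m+2\int_X(w_s-1)^2\big(2|\dd\xi_s|^2+\xi_s\partial_s\xi_s\big)\,\dd\m\\
&\le-\int_X\xi_s^2|\dd w_s|^2\,\dd\m.
\end{align*}
Let $C_f=\|f\|_2^2+1$. If $R$ is large enough, then for all $s\le T_0$
\[
\int_{B_r}(w_s-1)^2\,\dd\m+\int_0^s\!\!\int_{B_r}|\dd w_\sigma|^2\,\dd\m\,\dd\sigma
\le\|f\|_2^2+\int_{X\setminus B_R}\xi_0^2\,\dd\m\le C_f.
\]
By~\eqref{eq:energy}, the same bound holds with $\sP_sf$ in place of $w_s-1$.

The function $z_s=w_s-1-\sP_sf$ vanishes on $B_r$ at $s=0$. We test the difference of the two equations~\eqref{eq:heat} with $\chi_rz_s$ and use~\eqref{eq:monotone}. This gives
\[
\frac12\int_X\chi_rz_t^2\,\dd\m\le\frac2r\int_0^t\!\!\int_{B_r}|z_s|\big(|\dd w_s|+|\dd\sP_sf|\big)\,\dd\m\,\dd s\le\frac{8C_f\sqrt t}{r}.
\]
Thus $\limsup_{R\to\infty}\int_{B_{r/2}}z_t^2\,\dd\m\le16C_f\sqrt t/r$. Since $r$ is arbitrary, the claim follows.
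\end{proof}

\subsection{Linearization}

\begin{proposition}[From $W_2$ to $\|\cdot\|_{-1}$]\label{prop:lin}
Let $t\in(0,T_0]$. If $\sH_t$ is $W_2$-Lipschitz with constant $L$, then
\begin{equation}\label{eq:neg}
\|\sP_tf-\sP_tg\|_{-1}\le L\,\|f-g\|_{-1}
\end{equation}
for all $f,g\in\Leb^2$ with $\|f-g\|_{-1}<+\infty$.
\end{proposition}

\begin{proof}
Fix $\phi\in\Lip_{bs}(X)$ and take $I=\{t\}$. Let $B=B_{2r}$ for some $r>0$. We call $h\in\Leb^\infty$ \emph{admissible} if it vanishes outside $B$ and
\[
\int_Xh\,\zeta\,\dd\m\le\|\,|\D\zeta|\,\|_{\Leb^2(B)}\quad\text{for all }\zeta\in\Lip_b(X).
\]
In particular, $\int_Xh\,\dd\m=0$. We divide the proof into three steps.

\smallskip
\textit{Step 1: the distance at time $0$}. Let $h$ be admissible, let $u\in\Leb^\infty$ have bounded support, and set $M=\|u\|_\infty+\|h\|_\infty$. Take $\eps>0$ with $\eps M<1$, and take $R$ so large that $B_R$ contains $B$ and the support of~$u$. The densities $\rho_s=\one_{B_R}+\eps(u+sh)$, $s\in[0,1]$, are non-negative and have the same mass. They are at least $1-\eps M$ on~$B$.

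Let $\zeta\in\Lip_b(X)$ and $q_s=\|\,|\D Q_s\zeta|\,\|_{\Leb^2(B)}$. By~\eqref{eq:HJ},
\[
\frac{\dd^+}{\dd s}\int_XQ_s\zeta\,\rho_s\,\dd\m\le\eps q_s-\frac{1-\eps M}2\,q_s^2\le\frac{\eps^2}{2(1-\eps M)}.
\]
Integrating in $s$ and using~\eqref{eq:kant}, we obtain $W_2^2(\rho_0\m,\rho_1\m)\le\eps^2/(1-\eps M)$.

\smallskip
\textit{Step 2: the distance at time $t$}. For $a>0$, let
\[
\ell_a(x)=\sup\Big\{\frac{|\phi(y)-\phi(x)|}{\sd(x,y)}:0<\sd(x,y)<3a\Lip(\phi)\Big\},
\]
with $\sup\emptyset=0$. Points $y$ with $\sd(x,y)\ge3a\Lip(\phi)$ do not lower the infimum defining $Q_1(a\phi)(x)$. Hence $Q_1(a\phi)\ge a\phi-\frac12a^2\ell_a^2$. By dominated convergence, $\ell_a\to|\D\phi|$ in $\Leb^2$ as $a\to0^+$.

We have $0\le\sP_t\rho_1\le1+\eps M$. Therefore \eqref{eq:kant}, the assumption and Step~1 give
\[
a\pair{\sP_t\rho_1-\sP_t\rho_0,\phi}\le\frac{L^2\eps^2}{2(1-\eps M)}+\frac{a^2}2(1+\eps M)\|\ell_a\|_2^2.
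\]
By Lemma~\ref{lem:constant} and homogeneity, the left-hand side tends to $a\eps(\Phi_t(u+h)-\Phi_t(u))$ as $R\to+\infty$. We now choose $a=\kappa\eps$ with $\kappa>0$, divide by $\kappa\eps^2$ and let $\eps\to0^+$, getting
\[
\Phi_t(u+h)-\Phi_t(u)\le\frac{L^2}{2\kappa}+\frac\kappa2\,\|\,|\D\phi|\,\|_2^2.
\]
The functions $u$ we considered are dense in $\Leb^2$. Optimizing in $\kappa$, we conclude that $\sN(h)\le L\|\,|\D\phi|\,\|_2$ for every admissible~$h$.

\smallskip
\textit{Step 3: duality}. Let $\psi\in\K$ and $\Lambda>L\|\,|\D\phi|\,\|_2$. By Step~2, $\pair{h,\psi}\le\Lambda$ for all admissible~$h$. By the Bipolar Theorem in $\Leb^1(B)$, there are $\zeta_k\in\Lip_b(X)$ such that $\|\,|\D\zeta_k|\,\|_{\Leb^2(B)}\le\Lambda$ and $\zeta_k\to\psi$ in $\Leb^1(B)$. Since $\psi$ is bounded by Lemma~\ref{lem:N}, after a truncation the convergence holds in $\Leb^2(B)$.

Using $\chi_r\zeta_k$ in~\eqref{eq:Ch}, we find $[\chi_r\psi]\le\Lambda+\frac2r\|\psi\|_2$. Letting $r\to+\infty$, we get $[\psi]\le\Lambda$. As $\psi\in\K$ and $\Lambda$ were arbitrary, Lemma~\ref{lem:N} yields
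\[
\pair{\sP_tf-\sP_tg,\phi}\le\sN(f-g)\le L\,\|\,|\D\phi|\,\|_2\,\|f-g\|_{-1}.
\]
This holds for all $\phi\in\Lip_{bs}(X)$, so \eqref{eq:neg} follows from~\eqref{eq:Ch}.
\end{proof}

\section{Action estimates along oscillating curves}\label{sec:action}

In this section we fix $\phi\in\Lip_{bs}(X)$ and an open interval $I\subset(0,+\infty)$. We assume that
\begin{equation}\label{eq:bounded}
\Lambda=\sup\{[\psi]:\psi\in\K_{I,\phi}\}<+\infty.
\end{equation}
Then $\K$ is bounded in $\V$, and the formula $\sN(j)=\sup_{\psi\in\K}\pair{j,\psi}$ extends $\sN$ to a sublinear and Lipschitz functional on $\V'$. For $h\in\Leb^2$ and $b\in\Leb^2(TX)$, we have
\begin{equation}\label{eq:Nbounds}
\sN(h)\le\|\phi\|_2\|h\|_2,\qquad\sN(\dd^*b)\le\Lambda\|b\|_2.
\end{equation}

\subsection{Action along heated segments}

The following result is the rigorous form of~\eqref{eq:formal}. It is important that the fields $b_\tau$ can be chosen freely.

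\begin{lemma}[Action estimate]\label{lem:action}
Let $v,h\in\V$, and let $\lambda>0$ and $t$ be such that $t,t+\lambda\in I$. For each $\tau\in[0,1]$, let $v_\tau=v+\tau h$ and $b_\tau\in\sJ(\dd v_\tau)$. Then
\[
\Phi_t(v+h)-\Phi_{t+\lambda}(v)\le\sup_{\tau\in[0,1]}\sN(h+\lambda\,\dd^*b_\tau).
\]
\end{lemma}

\begin{proof}
Let $M$ denote the right-hand side, which is finite, and fix $\eta>0$.

\smallskip
\textit{Step 1: approximate subgradients in $\Leb^2$}. We claim that there is a bounded family $(j_\tau)_{\tau\in[0,1]}$ in $\Leb^2$ such that
\begin{equation}\label{eq:approx}
\sN(h+\lambda j_\tau)\le M+\eta,\qquad
\Ch(w)\ge\Ch(v_\tau)+\pair{j_\tau,w-v_\tau}-2\eta\quad\text{for all }w\in\Leb^2.
\end{equation}
Fix $\tau$ and consider the convex and weakly compact subset of $\Leb^2\times\R$
\[
\mathscr C=\Big\{\Big(v_\tau-s\lambda\psi,\ \Ch(v_\tau)-s\big(M-\pair{h,\psi}\big)-\eta\Big):s\in[0,1],\ \psi\in\K\Big\}.
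\]
By Lemma~\ref{lem:subgrad} and the definition of $M$,
\[
\Ch(v_\tau-s\lambda\psi)\ge\Ch(v_\tau)-s\pair{\lambda\,\dd^*b_\tau,\psi}\ge\Ch(v_\tau)-s\big(M-\pair{h,\psi}\big).
\]
So $\mathscr C$ does not meet the epigraph of $\Ch$, and a closed hyperplane strictly separates the two sets. This hyperplane is not vertical, since both sets contain a point with first coordinate $v_\tau$. It is thus the graph of a function $w\mapsto c+\pair{j_\tau,w-v_\tau}$, with $j_\tau\in\Leb^2$, lying below $\Ch$ and above $\mathscr C$.

The choice $s=0$ gives $\Ch(v_\tau)-\eta\le c\le\Ch(v_\tau)$. The choice $s=1$ then gives $\pair{h+\lambda j_\tau,\psi}\le M+\eta$ for all $\psi\in\K$. This proves~\eqref{eq:approx} with $\eta$ in place of $2\eta$. Since $\Ch$ is continuous along the segment, the same $j_\tau$ satisfies~\eqref{eq:approx} at all nearby parameters. By compactness finitely many functions suffice, which proves the claim.

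\smallskip
\textit{Step 2: a splitting scheme}. Let $C=\sup_\tau\|j_\tau\|_2$. Given $k\in\mathbb N$, set $\sigma=\lambda/k$, $\tau_l=l/k$ and
\[
w_0=v,\qquad w_{l+1}=\sP_\sigma w_l+\tfrac1k(h+\lambda j_{\tau_l}),\qquad l=0,\dots,k-1.
\]
Then $w_{l+1}-v_{\tau_{l+1}}=\sP_\sigma w_l-v_{\tau_l}+\sigma j_{\tau_l}$. By~\eqref{eq:EVI} and~\eqref{eq:approx},
\[
\|\sP_\sigma w_l-v_{\tau_l}\|_2^2+2\sigma\pair{j_{\tau_l},\sP_\sigma w_l-v_{\tau_l}}\le\|w_l-v_{\tau_l}\|_2^2+4\sigma\eta.
\]
Completing the square and summing over $l$, we get
\begin{equation}\label{eq:track}
\|w_k-(v+h)\|_2^2\le4\lambda\eta+\lambda^2C^2/k.
\end{equation}
On the other hand, the times $t_l=t+\lambda-l\sigma$ belong to $I$, and so
\[
\Phi_{t_{l+1}}(w_{l+1})-\Phi_{t_l}(w_l)=\Phi_{t_{l+1}}(w_{l+1})-\Phi_{t_{l+1}}(\sP_\sigma w_l)\le\tfrac1k\sN(h+\lambda j_{\tau_l})\le\tfrac1k(M+\eta).
\]
Summing, we obtain $\Phi_t(w_k)-\Phi_{t+\lambda}(v)\le M+\eta$. Thanks to~\eqref{eq:track}, it remains to let $k\to+\infty$ and then $\eta\to0^+$.
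\end{proof}

\subsection{Oscillating patterns}

Define $F\colon\R^2\to[-1,0]$ by
\[
F(y)=\max_{n\in\Z^2}\,\min\big\{y_1-n_1,\ y_2-n_2,\ -(y_1-n_1)-(y_2-n_2)\big\}.
\]
The inner minimum tends to $-\infty$ as $|y-n|\to+\infty$. Hence $F$ is $\Z^2$-periodic, Lipschitz and piecewise affine. Let $E_1,E_2,E_3$ be the open sets on which $F$ is locally affine with gradient $(1,0)$, $(0,1)$ and $(-1,-1)$ respectively. They are disjoint and cover $\R^2$ up to a null set. Since $\nabla F$ has mean zero, each of them fills one third of the unit square.

Fix Borel functions $f_1,f_2,f_3\in\V$ and fields $b_i\in\sJ(\dd f_i)$. We write
\[
\bar f=f_1+f_2+f_3,\qquad \bar b=b_1+b_2+b_3,\qquad G=\sum_{i=1}^3|\dd f_i|,\qquad S=\sum_{i=1}^3[f_i],
\]
so that $[\bar f]\le\|G\|_2\le S$. Let $\Theta=(f_1-\bar f/3,\,f_2-\bar f/3)\colon X\to\R^2$. For $\eps>0$ and $y\in[0,1]^2$, we define the oscillating field
\[
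b_{\eps,y}=\sum_{i=1}^3\one_{E_i}(\Theta/\eps+y)\,b_i.
\]
Finally, we fix $\theta\in(0,1)$ and let
\begin{equation}\label{eq:delta}
\delta=2\sqrt\theta\,S+[\bar f]/\sqrt\theta.
\end{equation}

\begin{lemma}[Adding an oscillating flux]\label{lem:osc}
For all $h\in\V_0'$ and $\gamma>0$ there is $\eps>0$ such that
\[
\sN(h)\le\sN(h+\dd^*b_{\eps,y})+\Lambda\delta+\gamma\quad\text{for a.e. }y\in[0,1]^2.
\]
\end{lemma}

\begin{proof}
Since $\sN$ is Lipschitz on $\V'$, we may assume that $h\in\Leb^2$. It is enough to prove the inequality with $C\gamma$ in place of $\gamma$, where $C$ denotes constants depending only on $\Lambda$ and $\|\phi\|_2$.

\smallskip
\textit{Step 1: choice of the segment}. Pick $t\in I$ and $u\in\Leb^2$ such that
\[
\sN(h)\le\Phi_t(u+h)-\Phi_t(u)+\gamma.
\]
If $Y\subset X$ is compact, the functions $(1-k\,\sd(\cdot,Y))^+$ converge to $\one_Y$ in $\Leb^2$ as $k\to+\infty$. By locality, their differentials vanish outside the sets $\{0<\sd(\cdot,Y)<1/k\}$, which decrease to~$\emptyset$. Taking linear combinations, we find $u',h'\in\Lip_{bs}(X)$ and a Borel set $A$ such that
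\[
\|u-u'\|_2<\gamma,\quad\|h-h'\|_2<\gamma,\quad\|G\one_A\|_2<\gamma,\quad\dd u'=\dd h'=0\ \ \m\text{-a.e. outside }A.
\]
Adding to $A$ the complement of a large ball, we may also assume that $\chi=\chi_r$ equals $1$ outside $A$ for some~$r$. Next we choose $\lambda>0$ such that
\[
t+\lambda\in I,\qquad\|\sP_\lambda u'-u'\|_2<\gamma,\qquad\lambda\big([u']+[h']\big)<\gamma.
\]
Finally, we choose $\eps>0$ such that $\eps[\chi]<\gamma$ and $\eps\|\chi\|_2<\lambda\gamma$.

\smallskip
\textit{Step 2: the oscillation}. By Fubini's Theorem, for a.e.\ $y$ the sets $U_i=\{\Theta/\eps+y\in E_i\}$ cover $X$ up to an $\m$-null set. Fix such a $y$.

Let $F_\theta\colon\R\to[0,1]$ be a $1$-periodic Lipschitz function with slope $1-1/\theta$ on $(0,\theta)$ and slope $1$ on $(\theta,1)$. For $z\in[0,1]$, let $A_z=\{\bar f/(3\eps)+z\in(0,\theta)+\Z\}$. Each point of $X$ belongs to $A_z$ for a set of $z$ of length~$\theta$. Hence we can fix $z$ such that $\{\bar f/(3\eps)+z\in\{0,\theta\}+\Z\}$ is $\m$-null and
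\begin{equation}\label{eq:z}
\big\|\big(2G+|\dd\bar f|/\theta\big)\one_{A_z}\big\|_2\le\sqrt\theta\,\big\|2G+|\dd\bar f|/\theta\big\|_2\le\delta.
\end{equation}
We now define
\[
g_0=\eps F\big(\Theta/\eps+y\big)+\eps F_\theta\big(\bar f/(3\eps)+z\big),\qquad g=\chi g_0.
\]
Then $|g_0|\le\eps$. Being a Lipschitz function of $(f_1,f_2,f_3)$, the function $g_0$ differs by a constant from an element of $\V$, and so $g\in\V$.

The set $U_i$ is a countable union of Borel sets on which the first summand of $g_0$ differs by a constant from $f_i-\bar f/3$. The second summand is treated in the same way. By locality and the Leibniz rule,
\begin{equation}\label{eq:dg}
\dd g=\chi\Big(\dd f_i-\frac{\one_{A_z}}{3\theta}\,\dd\bar f\Big)+g_0\,\dd\chi\quad\m\text{-a.e. on }U_i.
\end{equation}

\smallskip
\textit{Step 3: the action estimate}. Let $v=u'+g/\lambda$ and $v_\tau=v+\tau h'$. By~\eqref{eq:dg}, we have $\lambda\,\dd v_\tau=\dd f_i$ on $U_i\setminus(A\cup A_z)$. We can therefore choose $\hat b_\tau\in\sJ(\dd v_\tau)$ such that $\lambda\hat b_\tau=b_{\eps,y}$ outside $A\cup A_z$. On $A\cup A_z$ we use $|\lambda\hat b_\tau|=|\lambda\,\dd v_\tau|$ and $|b_{\eps,y}|\le G$. This gives
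\[
|\lambda\hat b_\tau-b_{\eps,y}|\le2G\one_A+\big(2G+|\dd\bar f|/\theta\big)\one_{A_z}+\eps|\dd\chi|+\lambda\big(|\dd u'|+|\dd h'|\big).
\]
By Step~1 and~\eqref{eq:z}, we get $\|\lambda\hat b_\tau-b_{\eps,y}\|_2\le\delta+4\gamma$ for all $\tau\in[0,1]$. Also, $\|g/\lambda\|_2<\gamma$. By Step~1, Lemma~\ref{lem:action} and~\eqref{eq:Nbounds}, we conclude that
\begin{align*}
\sN(h)&\le\Phi_t(v+h')-\Phi_{t+\lambda}(v)+C\gamma\\
&\le\sup_{\tau\in[0,1]}\sN(h'+\lambda\,\dd^*\hat b_\tau)+C\gamma
\le\sN(h+\dd^*b_{\eps,y})+\Lambda\delta+C\gamma.\qedhere
\end{align*}
\end{proof}

\subsection{Averaging over translations}

We now iterate Lemma~\ref{lem:osc}. The outcome is that the Laplacian is additive when tested against~$\K$.

\begin{proposition}[Additivity]\label{prop:add}
Assume~\eqref{eq:bounded}. For all $f_1,f_2,f_3\in\V$ and all $b_i\in\sJ(\dd f_i)$, we have
\begin{equation}\label{eq:add}
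\sN\big(\dd^*(b_1+b_2+b_3)\big)\le9\Lambda\,\big([f_1]+[f_2]+[f_3]\big)^{1/2}\,[f_1+f_2+f_3]^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1: regular fields}. Assume that $b_1,b_2,b_3$ are regular. By Lemma~\ref{lem:regular}\ref{it:module}, so are all the fields $b_{\eps,y}$. Fix $k\in\mathbb N$ and $\gamma>0$, and set $h_0=-\frac k3\,\dd^*\bar b$ and $\zeta_i^0=0$. For $l=1,\dots,k$ we shall choose $\eps_l$ and $y_l$, and set
\[
h_l=h_{l-1}+\dd^*b_{\eps_l,y_l}\in\V_0',\qquad
\zeta_i^l=\zeta_i^{l-1}+\one_{E_i}(\Theta/\eps_l+y_l)-\tfrac13.
\]
We let $\eps_l$ be given by Lemma~\ref{lem:osc} for $h_{l-1}$ and $\gamma$. At each point of $X$, the function $y\mapsto\one_{E_i}(\Theta/\eps_l+y)-\frac13$ has mean zero on $[0,1]^2$. Therefore
\[
\int_{[0,1]^2}\sum_{i=1}^3\Big(\zeta_i^{l-1}+\one_{E_i}(\Theta/\eps_l+y)-\tfrac13\Big)^2\dd y=\sum_{i=1}^3(\zeta_i^{l-1})^2+\tfrac23.
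\]
We integrate this identity against $G^2\m$. Since Lemma~\ref{lem:osc} excludes only a null set of translations, we can choose $y_l$ such that
\[
\sN(h_{l-1})\le\sN(h_l)+\Lambda\delta+\gamma,\qquad
\sum_{i=1}^3\|G\zeta_i^l\|_2^2\le\sum_{i=1}^3\|G\zeta_i^{l-1}\|_2^2+S^2.
\]
After $k$ steps we have $h_k=\dd^*(\sum_i\zeta_i^kb_i)$, and $|\sum_i\zeta_i^kb_i|^2\le G^2\sum_i(\zeta_i^k)^2$. So~\eqref{eq:Nbounds} gives $\sN(h_k)\le\Lambda S\sqrt k$, and hence
\[
\tfrac k3\,\sN(-\dd^*\bar b)=\sN(h_0)\le\Lambda S\sqrt k+k(\Lambda\delta+\gamma).
\]
We divide by $k$ and let $k\to+\infty$ and $\gamma\to0^+$, getting $\sN(-\dd^*\bar b)\le3\Lambda\delta$. Replacing $(f_i,b_i)$ with $(-f_i,-b_i)$, we also get $\sN(\dd^*\bar b)\le3\Lambda\delta$.

If $[\bar f]>0$, we choose $\theta=[\bar f]/(2S)$ in~\eqref{eq:delta}, so that $\delta\le3\sqrt{S[\bar f]}$. If $[\bar f]=0$, we let $\theta\to0^+$. In both cases \eqref{eq:add} follows.

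\smallskip
\textit{Step 2: general fields}. Fix $\psi\in\K$ and $s>0$. By Lemma~\ref{lem:regular}\ref{it:dense}, there are $f_i^k\to f_i+s\psi$ in $\V$ and regular fields $b_i^k\in\sJ(\dd f_i^k)$. These fields are bounded in $\Leb^2(TX)$, so \eqref{eq:monotone} implies $\liminf_k\pair{\dd^*(b_i^k-b_i),\psi}\ge0$. We sum over $i$ and apply Step~1, which yields
\[
\pair{\dd^*\bar b,\psi}\le9\Lambda\Big(\sum_{i=1}^3[f_i+s\psi]\Big)^{1/2}[\bar f+3s\psi]^{1/2}.
\]
It remains to let $s\to0^+$ and to take the supremum over $\psi\in\K$.
\end{proof}

\section{Linearity of the heat flow}\label{sec:main}

\subsection{Superposition of solutions}

We use the action estimate once more, this time along the sum of two heat flows.

\begin{proposition}[Superposition]\label{prop:super}
Let $I\subset(0,+\infty)$ be an open interval such that \eqref{eq:bounded} holds for every $\phi\in\Lip_{bs}(X)$. Then
\begin{equation}\label{eq:super}
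\sP_a(\sP_sf+\sP_sg)=\sP_{a+s}(f+g)
\end{equation}
for all $a\in I$, $s\ge0$ and $f,g\in\Leb^2$. If such intervals exist arbitrarily close to $0$, then the heat flow is linear and $\Ch$ is quadratic.
\end{proposition}

\begin{proof}
\textit{Step 1: short times}. Let $a\in I$ and $s_0>0$ be such that $a+s_0\in I$. Fix $\phi\in\Lip_{bs}(X)$ and set
\[
w_s=\sP_sf+\sP_sg,\qquad\Psi(s)=\Phi_{a+s_0-s}(w_s),\qquad s\in[0,s_0].
\]
The function $\Psi$ is continuous on $[0,s_0]$ and locally Lipschitz on $(0,s_0]$. For a.e.\ $s\in(0,s_0)$, the derivative $\Psi'(s)$ exists and, by~\eqref{eq:heat}, so does $\dot w_s\in\Leb^2$. Moreover, $\dot w_s=-\dd^*(b'+b'')$ with $b'\in\sJ(\dd\sP_sf)$ and $b''\in\sJ(\dd\sP_sg)$.

Fix such an $s$, a function $h\in\V$ and a small $\lambda>0$. Set $t=a+s_0-s-\lambda$ and choose $b_\tau\in\sJ(\dd(w_s+\tau\lambda h))$. By Lemma~\ref{lem:action} and~\eqref{eq:Nbounds},
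\begin{align*}
\Phi_t(w_s+\lambda h)-\Psi(s)&\le\lambda\sup_{\tau\in[0,1]}\sN(h+\dd^*b_\tau)\\
&\le\lambda\|\phi\|_2\|h-\dot w_s\|_2+\lambda\sup_{\tau\in[0,1]}\sN\big(\dd^*(b_\tau-b'-b'')\big).
\end{align*}
We apply Proposition~\ref{prop:add} to $w_s+\tau\lambda h$, $-\sP_sf$ and $-\sP_sg$, whose sum is $\tau\lambda h$. It shows that the last supremum is at most $O(\sqrt\lambda)$. We also have
\[
\Psi(s+\lambda)=\Phi_t(w_{s+\lambda})\le\Phi_t(w_s+\lambda h)+\lambda\|\phi\|_2\|h-\dot w_s\|_2+o(\lambda).
\]
Hence $\Psi'(s)\le2\|\phi\|_2\|h-\dot w_s\|_2$. As $\V$ is dense in $\Leb^2$, we get $\Psi'(s)\le0$.

Thus $\Psi(s_0)\le\Psi(0)$, that is, $\pair{\sP_aw_{s_0}-\sP_{a+s_0}(f+g),\phi}\le0$. Since $\phi$ ranges over a dense linear subspace of $\Leb^2$, identity~\eqref{eq:super} holds for $s=s_0$.

\smallskip
\textit{Step 2: all times}. Suppose that \eqref{eq:super} holds, for all $f$ and $g$, at two times $s$ and $s'$. Then
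\[
\sP_a(\sP_{s+s'}f+\sP_{s+s'}g)=\sP_{s'}\sP_a(\sP_sf+\sP_sg)=\sP_{a+s+s'}(f+g).
\]
Together with Step~1, this proves~\eqref{eq:super} for all $s\ge0$.

\smallskip
\textit{Step 3: conclusion}. If we can let $a\to0^+$ in~\eqref{eq:super} along a sequence, then $\sP_s$ is additive. Being homogeneous, it is linear. By~\eqref{eq:energy},
\[
\Ch(f)=\lim_{s\to0^+}\frac{\|f\|_2^2-\|\sP_sf\|_2^2}{4s}
\]
for all $f\in\V$, so $\Ch$ satisfies the parallelogram identity.
\end{proof}

\subsection{The main result}

We first characterize infinitesimal Hilbertianity by a Lipschitz property which carries no curvature information.

\begin{theorem}[Characterization of linearity]\label{thm:neg}
Let $(X,\sd,\m)$ satisfy \ref{A1}--\ref{A3}. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item\label{it:quad} The Cheeger energy is quadratic.
\item\label{it:one} Inequality~\eqref{eq:neg} holds with $L=1$ for all $t>0$.
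\item\label{it:L} There is $T>0$ such that, for each $t\in(0,T)$, inequality~\eqref{eq:neg} holds with some $L=L(t)<+\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
If~\ref{it:quad} holds, then $\sP_t$ is linear and self-adjoint. Since $[\sP_t\psi]\le[\psi]$, we get~\ref{it:one}, which clearly implies~\ref{it:L}.

Assume~\ref{it:L}. The best constant
\[
L_\star(t)=\sup\big\{\pair{\sP_tf-\sP_tg,\psi}:\|f-g\|_{-1}\le1,\ [\psi]\le1\big\}
\]
is finite on $(0,T)$. It is lower semicontinuous, being a supremum of continuous functions. By Baire's Theorem, arbitrarily close to $0$ there are open intervals $I$ such that $L_I=\sup_IL_\star<+\infty$.

For such an $I$ and any $\phi\in\Lip_{bs}(X)$, we have $\sN_{I,\phi}(h)\le L_I[\phi]$ whenever $\|h\|_{-1}\le1$. By~\eqref{eq:bipolar}, condition~\eqref{eq:bounded} holds with $\Lambda\le L_I[\phi]$. So \ref{it:quad} follows from Proposition~\ref{prop:super}.
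\end{proof}

\begin{theorem}[Weak contraction implies linearity]\label{thm:main}
Let $(X,\sd,\m)$ satisfy \ref{A1}--\ref{A3}. Assume that there are $T>0$ and a function $\sfc\colon(0,T)\to[0,+\infty)$ such that
\[
W_2(\sH_t\mu,\sH_t\nu)\le\sfc(t)\,W_2(\mu,\nu)\quad\text{for all }t\in(0,T)\text{ and }\mu,\nu\in\mathscr D.
\]
Then the Cheeger energy is quadratic and the heat flow is linear.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:lin}, inequality~\eqref{eq:neg} holds with $L=\sfc(t)$ for all $t<\min\{T,T_0\}$. We conclude by Theorem~\ref{thm:neg}.
\end{proof}

\subsection{Application to \texorpdfstring{$\RCD$}{RCD} spaces}

In this subsection, inequalities~\eqref{eq:sharp} and~\eqref{eq:weak} are understood for $\mu,\nu\in\mathscr D$.

\begin{corollary}[Self-improvement of contraction]
Let $(X,\sd,\m)$ be a $\CD(K,\infty)$ space satisfying \ref{A1} and~\ref{A2}. The following are equivalent.
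\begin{enumerate}[label=(\roman*)]
\item $\sH_t$ is $W_2$-Lipschitz for all sufficiently small $t>0$.
\item $(X,\sd,\m)$ is an $\RCD(K,\infty)$ space.
\item Inequality~\eqref{eq:sharp} holds for all $t>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The $\CD(K,\infty)$ condition implies~\ref{A3}, see~\cite{S06}. Hence (i) implies (ii) by Theorem~\ref{thm:main}. That (ii) implies (iii) is proved in~\cite{AGS14b,AGMR15}, and (iii) trivially implies~(i).
\end{proof}

Recall that $(X,\sd,\m)$ has the \emph{Sobolev-to-Lipschitz property} if every $f\in\V$ with $|\dd f|\le1$ has a $1$-Lipschitz representative. Some condition of this kind is needed in order to deduce curvature bounds from contraction, because $\sH_t$ is the identity when $\Ch\equiv0$.

\begin{corollary}[Kuwada duality without linearity]
Let $(X,\sd,\m)$ satisfy \ref{A1}--\ref{A3} and the Sobolev-to-Lipschitz property. Let $\sfc\colon[0,+\infty)\to(0,+\infty)$ be measurable, with $\sfc(0)=1$ and with $\sfc$ and $1/\sfc$ locally bounded. The following are equivalent.
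\begin{enumerate}[label=(\roman*)]
\item Inequality~\eqref{eq:weak} holds for all $t>0$.
\item $\Ch$ is quadratic and $\BE_w(\sfc,\infty)$ holds, that is, $|\dd\sP_tf|^2\le\sfc^2(t)\,\sP_t(|\dd f|^2)$ $\m$-a.e.\ for all $f\in\V$ and $t>0$.
\end{enumerate}
In particular, $(X,\sd,\m)$ is an $\RCD(K,\infty)$ space if and only if \eqref{eq:sharp} holds for all $t>0$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, $\Ch$ is quadratic under either condition. For a quadratic Cheeger energy, the equivalence of~\eqref{eq:weak} and $\BE_w(\sfc,\infty)$ is the Kuwada duality theorem of~\cite[Section~3]{St22}. Under the present assumptions, condition (ii) with $\sfc(t)=e^{-Kt}$ is equivalent to $\RCD(K,\infty)$ by~\cite{AGS15}.
\end{proof}

\subsection{Application to Finsler manifolds and Carnot groups}

A \emph{sub-Finsler Carnot group} is a Carnot group with its Haar measure and with the Carnot--Carath\'eodory distance induced by an arbitrary norm on the first layer. The groups of step one are the finite-dimensional normed spaces.

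\begin{corollary}[Failure of weak contraction]
The following hold.
\begin{enumerate}[label=(\roman*)]
\item Consider a complete, connected and reversible Finsler manifold, with a smooth positive measure satisfying~\ref{A3}. If it is not Riemannian, then there are times $t_k\to0^+$ such that $\sH_{t_k}$ is not $W_2$-Lipschitz.
\item On a sub-Finsler Carnot group, $\sH_t$ is $W_2$-Lipschitz for some $t>0$ if and only if the norm comes from a scalar product.
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases the space is locally doubling and supports a local Poincar\'e inequality. By~\cite{C99}, we have $|\dd f|=|\D f|$ $\m$-a.e.\ for $f\in C_c^\infty$, and this slope is the dual norm of the (horizontal) differential of~$f$. If $\Ch$ is quadratic, then $|\dd f|^2$ satisfies the parallelogram identity $\m$-a.e., see~\cite[Chapter~2]{G18}. By continuity, the dual norm is then Euclidean at every point. So (i) follows from Theorem~\ref{thm:main}.

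On a Carnot group, the dilation of ratio $r$ conjugates $\sH_t$ to $\sH_{r^2t}$ and multiplies $W_2$ by~$r$. Hence, if $\sH_t$ is $W_2$-Lipschitz for one $t>0$, it is so for all $t>0$, and Theorem~\ref{thm:main} applies again. The converse implication in (ii) is the estimate of~\cite{M08,K10} recalled in the introduction.
\end{proof}

\end{document}
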